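# Cannon's conjecture without a group: spheres and carpets with quasi-Möbius symmetries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a metric 2-sphere in which every triple can be mapped to a uniformly separated triple by a uniformly quasi-Möbius homeomorphism. We prove that $Z$ is quasisymmetric to the round sphere unless all its quasi-Möbius homeomorphisms fix a common point. This removes both the attainment hypothesis and the group from a theorem of Bonk and Kleiner, and it contains the recently proved Cannon conjecture. We also prove that every Sierpiński carpet with such symmetries is quasisymmetric to the limit set of a convex cocompact Kleinian group.

## 1. Introduction

A *sphere* is a metric space homeomorphic to $\mathbb S^2$. It is a *quasisphere* if it is quasisymmetric to the round $\mathbb S^2$. A *carpet* is a metric space homeomorphic to the Sierpiński carpet. We abbreviate quasisymmetric and quasi-Möbius to QS and QM; the definitions are those of [BK2, §2].

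### Previous results

Let $G$ be a hyperbolic group whose boundary is a sphere. Bonk and Kleiner [BK2, Theorem 1.1] proved that if $\partial G$ attains its Ahlfors regular conformal dimension, then $\partial G$ is a quasisphere, so $G$ acts geometrically on $\mathbb H^3$. They remarked that, given attainment, their argument needs only a sufficiently large set of uniformly QM maps with no common fixed point. Pal and Sardar [PS] treat the relatively hyperbolic case, also assuming attainment.

Without attainment, the conclusion was obtained for Coxeter groups [BoK] and cubulated groups [M, Ha]. The best previous result is OpenAI's theorem [O] of September 2026, which proves it for every such $G$ and so settles Cannon's conjecture. By the doubling argument of [KK], that theorem also settles the analogous conjecture for hyperbolic groups with carpet boundary.

These results all need either attainment or a discrete group. We need neither.

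### New results

Following [D], a compact metric space *has QM symmetries* if there are $\eta$ and $\delta>0$ such that every triple of distinct points is mapped to a $\delta$-separated triple by some $\eta$-QM self-homeomorphism. These maps need not form a discrete set, and the group they generate need not be uniformly QM.

**Theorem A.** *Let $Z$ be a sphere with QM symmetries. Exactly one of the following holds.*

*(a) $Z$ is a quasisphere.*

*(b) Some point $a$ is fixed by all QM homeomorphisms of $Z$. Moreover, these homeomorphisms preserve a partition of $Z\setminus\{a\}$ into relatively closed, nowhere dense sets without compact components.*

Case (b) occurs. The compactification of $(\mathbb R^2,|\Delta x|+|\Delta y|^{1/2})$ has QM symmetries and Ahlfors regular conformal dimension 3 [BK2, §1]. We do not classify the spheres in case (b). For carpets there is no exceptional case.

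**Theorem B.** *Every carpet with QM symmetries is quasisymmetric to the limit set of a convex cocompact discrete subgroup of $\operatorname{Isom}(\mathbb H^3)$.*

**Corollary C.** *Let $Y$ be a proper geodesic Gromov hyperbolic space. Suppose that self-quasi-isometries with uniform constants move any point to within a uniformly bounded distance of any other.*

1. *If $\partial Y$ is a sphere, then $Y$ is quasi-isometric to $\mathbb H^3$ if and only if its quasi-isometries have no common fixed point in $\partial Y$.*
2. *If $\partial Y$ is a carpet, then $Y$ is quasi-isometric to a convex cocompact Kleinian group.*

The first step needs no global maps. Call $Z$ *quasi-self-similar* if there are $\eta,\delta,r_0$ such that every ball of radius at most $r_0$ has an $\eta$-QS embedding into $Z$ whose image has diameter at least $\delta$. Call a family of continuous real functions on open subsets of $Z$ *parallel* if every finite tuple $F$ of its members satisfies
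$$F(D)\subset F(\partial D)$$
for every open $D$ whose closure lies in their common domain. Thus the common level sets of the family leave every compact part of the domain, like the leaves of a lamination.

**Theorem D.** *A quasi-self-similar sphere $Z$ fails to be a quasisphere if and only if there is a nonconstant continuous function $u$ on an open disc $U\subset Z$ such that the family*
$$\{u\circ h:\ h\colon V\to U\text{ is a QS embedding},\ V\subset Z\text{ open}\}$$
*is parallel.*

For spheres, this makes precise the suggestion in [BK2, §6] that non-attainment in a self-similar space comes from a structure resembling a lamination.

### Relation to [O]

The construction in §3 adapts that of [O, §3] from bi-Lipschitz group elements to local QS maps. Record scales, crossing duality, the two envelopes, the annular estimate and integration over levels all appear there. So does the idea of comparing functions on differently punctured spheres, which [O] uses when the moduli grow exponentially.

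Two further ingredients drive our proof. Section 4 uses the maximum principle for parallel functions to blow up with no growth or Hölder hypothesis. Section 5 shows that the puncture is unique without using discreteness. No result of [O] is assumed.

## 2. Preliminaries

We use the basic theory of QS and QM maps [He, V]. In particular, a QM map between bounded spaces is QS. This is quantitative if some triple, and its image, have mutual distances comparable to the diameters of the respective spaces. We call this the *three-point criterion*.

We also use boundary bumping: if a continuum meets a closed set $E$ and is not contained in it, then each component of the intersection meets $\partial E$.

Let $Z$ be a nondegenerate metric continuum. Fix $\eta,\delta$ and $r_0\le\frac14\operatorname{diam}Z$. A *magnifier at $(x,r)$* is an $\eta$-QM homeomorphism of $Z$ that maps some $r/3$-separated triple in $B(x,r)$ to a $\delta$-separated triple. If $Z$ has QM symmetries, magnifiers exist for all $x$ and all $r\le r_0$.

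**Lemma 2.1.** *Let $g$ be a magnifier at $(x,r)$, and let $R\ge2$.*

*(a) The map $g$ is QS on $B(x,Rr)$, with distortion independent of $g,x,r$.*

*(b) As $R\to\infty$, $\operatorname{diam}g(Z\setminus B(x,Rr))\to0$ uniformly in $g,x,r$.*

*Proof.* Part (a) is the three-point criterion. For (b), let $x_1,x_2$ belong to the triple and let $y,z\notin B(x,Rr)$. Then
$$\frac{d(y,z)\,d(x_1,x_2)}{d(y,x_2)\,d(x_1,z)}\le\frac8{R-1}.$$
Hence $d(gy,gz)\le\delta^{-1}(\operatorname{diam}Z)^2\,\eta(8/(R-1))$. ∎

So QM symmetries imply quasi-self-similarity.

Let $f\colon B(x,Rr)\to Z$ be a QS embedding with image of diameter at least $\delta$, where $R\ge1$ and $r\le r_0$. By [He, Proposition 10.8],
$$\omega^{-1}\big(d(y,z)/r\big)\le d(fy,fz)\le\omega\big(d(y,z)/r\big).\tag{1}$$
Here $\omega$ is a homeomorphism of $[0,\infty)$ depending only on $Z,R,\delta$ and the distortion. If $Z$ is a sphere and $\bar B(y,sr)\subset B(x,Rr)$, then also
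$$f(B(y,sr))\supset B(fy,\kappa(s)),\tag{2}$$
where $\kappa(s)>0$ depends on $s$ and the same data. Indeed, the image is open by invariance of domain, its boundary is at distance at least $\omega^{-1}(s)$ from $fy$, and $Z$ is uniformly locally connected.

Now let $Z$ be a quasi-self-similar sphere. By (1) and compactness, $Z$ is doubling. Fix $\nu\ge1$ such that an $s$-separated subset of a $t$-ball has at most $C(t/s)^\nu$ points when $s\le t$.

By (1), (2) and the uniform local contractibility of $Z$, the space $Z$ is linearly locally contractible. Hence it is linearly locally connected (LLC) [BK1, §2]. Fix $L\ge1$ such that
$$\text{any two points of }B(y,s)\text{ are joined by a path in }B(y,Ls).\tag{3}$$

Let $N_k$ be a maximal $2^{-k}$-separated set. The *cells* $Q_z=B(z,2^{-k})$, $z\in N_k$, cover $Z$. For a family $\Gamma$ of continua, put
$$\operatorname{mod}_k\Gamma=\min\Big\{\sum_{z\in N_k}\rho(z)^2:\ \rho\ge0,\ \sum_{Q_z\cap\gamma\ne\emptyset}\rho(z)\ge1\text{ for all }\gamma\in\Gamma\Big\}.$$
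This is subadditive in $\Gamma$. Let $\Gamma(x,s)$ consist of the continua in $\{s\le d(x,\cdot)\le2s\}$ that meet both bounding metric spheres. Fix $j_0$ with $8\cdot2^{-j_0}\le r_0$, and set
$$M_n=\sup\{\operatorname{mod}_{j+n}\Gamma(x,2^{-j}):\ x\in Z,\ j\ge j_0\}.$$
Each $M_n$ is finite by doubling.

**Lemma 2.2.** *If $\sup_nM_n<\infty$, then $Z$ is a quasisphere.*

*Proof.* We use [BK1, Theorem 11.1]. Take $K$-approximations of a doubling LLC sphere, with mesh tending to zero. Suppose there are $C$ and $\lambda>1$ such that, for every ball $B$, the combinatorial 2-moduli of the chains joining $B$ to $Z\setminus\lambda B$ have upper limit less than $C$. The theorem states that the sphere is then a quasisphere.

By doubling and (3), our cells and their intersection graphs are $K$-approximations for a fixed $K$. Let $B=B(x,r)$ be small, and choose a dyadic $s\in[2r,4r)$. Consider a chain of cells from $B$ to $Z\setminus10B$, with $k$ large. Joining successive centres by (3) gives a path containing a member of $\Gamma(x,s)$. So if $\rho$ is optimal for $\Gamma(x,s)$, the weight
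$$z\mapsto\sum_{d(z,z')<(2L+1)2^{-k}}\rho(z')$$
is admissible for these chains. Its square sum is at most $C\sup_n M_n$. Larger balls are handled by a fixed finite cover of $Z$ by small balls and subadditivity. ∎

We need two facts of plane topology. A *rectangle* is an embedded copy of $[0,1]\times[0,3]$. A *crossing* of it is a continuum in $[0,1]\times[1,2]$ meeting both vertical sides. A crossing separates the top of the rectangle from the bottom.

**Lemma 2.3.** *For each $\varepsilon>0$ there are finitely many rectangles of diameter less than $\varepsilon$ such that every continuum of diameter at least $\varepsilon$ contains a crossing of one of them.*

*Proof.* Cover $Z$ by finitely many coordinate squares $(-1,1)^2$, in charts where $[-6,6]^2$ has diameter less than $\varepsilon$. The continuum meets one of these squares. It therefore has a subcontinuum in $[-2,2]^2$ joining that square to a side, say $x=2$. This in turn has a subcontinuum in $[1,2]\times[-2,2]$ joining $x=1$ to $x=2$. Use $[1,2]\times[-6,6]$ and its rotations. ∎

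**Lemma 2.4** (compare [O, §3]). *Let $\Pi$ be a closed disc and $F\colon\Pi\to[0,1]$ continuous. There is a continuous $v\colon\Pi\to[0,1]$ such that:*

- *$v=F$ on $\partial\Pi$;*
- *$\operatorname{osc}(v,\alpha)\le\operatorname{osc}(F,\alpha)$ for every path $\alpha$;*
- *every component of every level set of $v$ meets $\partial\Pi$.*

*Proof.* Let $\beta$ range over paths from $x$ to $\partial\Pi$, and put
$$G(x)=\inf_\beta\max_\beta F,\qquad v(x)=\sup_\beta\inf_\beta G.$$
Then $G\ge F$ and $v\le G$, with equality on $\partial\Pi$. For $x,y\in\alpha$ we have $G(y)\le\max(G(x),\max_\alpha F)$ and $G(x)\ge\min_\alpha F$. Hence $\operatorname{osc}(G,\alpha)\le\operatorname{osc}(F,\alpha)$. Likewise $\operatorname{osc}(v,\alpha)\le\operatorname{osc}(G,\alpha)$. In particular, both functions are continuous.

By construction, all components of $\{G<t\}$ and of $\{v>t\}$ meet $\partial\Pi$. Suppose a component $W$ of $\{v<t\}$ does not. Then $G\ge t$ on $W$. Since $v=t$ on $\partial W$, there are $x,y\in W$ with $v(x)<v(y)$. A path from $x$ to $y$ in $W$ gives $v(x)\ge\min(t,v(y))=v(y)$, a contradiction.

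Finally, suppose a component of $\{v=t\}$ misses $\partial\Pi$. By Zoretti's theorem [W, Chapter VI], it is enclosed by a Jordan curve $J$ in the interior of $\Pi$ that misses $\{v=t\}$. If $v>t$ on $J$, then $\{v<\min_Jv\}$ has a component inside $J$, which is impossible. The case $v<t$ on $J$ is symmetric. ∎

## 3. Proof of Theorem D

Call a point *planar* if it has an open neighbourhood that is quasisymmetric to an open subset of $\mathbb R^2$.

**Lemma 3.1.** *A function $u$ as in Theorem D is constant near every planar point of $U$.*

*Proof.* The point has a neighbourhood $V\subset U$ that is quasisymmetric to a round disc. Let $D$ correspond to a smaller concentric disc containing the point. For $p,p'\in D$ there is a QS homeomorphism $h$ of $V$ that is the identity off $D$ and sends $p$ to $p'$. The pair $(u,u\circ h)$ maps $\partial D$ into the diagonal, and hence also $D$. So $u(p)=u(p')$. ∎

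Thus a quasisphere carries no such $u$. For the converse, assume $Z$ is not a quasisphere. Then $M_n$ is unbounded by Lemma 2.2. We pass to subsequences freely.

### Step 1: functions of small energy

Let $n\to\infty$ through indices with $M_n=\max_{m\le n}M_m$, so that $M_n\to\infty$. Choose $x_n$ and $r_n=2^{-j_n}$ with
$$\operatorname{mod}_{j_n+n}\Gamma(x_n,r_n)\ge M_n/2.$$
At stage $n$ we use the cells of radius $\varepsilon_n=2^{-n}r_n$. Let $f_n\colon B(x_n,8r_n)\to Z$ be given by quasi-self-similarity.

By (1) and (2), there is a fixed $\varepsilon>0$ with the following property. For each $\gamma\in\Gamma(x_n,r_n)$, the set $f_n(\gamma)$ has diameter at least $\varepsilon$, and its $\varepsilon$-neighbourhood lies in $f_n(B(x_n,3r_n))$. Lemma 2.3 and subadditivity now give a fixed rectangle $\Pi\subset f_n(B(x_n,3r_n))$ such that
$$\Gamma_n=\{\gamma\in\Gamma(x_n,r_n):\ f_n(\gamma)\text{ contains a crossing of }\Pi\}$$
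has modulus at least $cM_n$. Put $\Pi_n=f_n^{-1}(\Pi)$ and $U=\operatorname{int}\Pi$.

The members of $\Gamma_n$ have finitely many cell-incidence vectors $\mathbf 1_\gamma$. Let $\pi$ be the point of least Euclidean norm in their convex hull. Then $\langle\pi,\mathbf 1_\gamma\rangle\ge|\pi|^2$ for all $\gamma\in\Gamma_n$, so $\pi/|\pi|^2$ is admissible. Thus there is a random $\gamma\in\Gamma_n$, taking finitely many values, with
$$\pi(z)=\mathbb P(\gamma\cap Q_z\neq\emptyset),\qquad\sum_z\pi(z)^2\le C/M_n.$$

For each of these $\gamma$, choose a crossing $\gamma'\subset\gamma$ of $\Pi_n$. Define $\chi_\gamma=\min(1,\operatorname{dist}(\cdot,\gamma')/\tau)$ on the component of $\Pi_n\setminus\gamma'$ containing the top, and $\chi_\gamma=0$ elsewhere. For small $\tau<\varepsilon_n$, this continuous function equals $0$ on the band $[0,1]\times[0,\frac12]$ and $1$ on the band $[0,1]\times[\frac52,3]$. It is locally constant off the closed $\tau$-neighbourhood of $\gamma$.

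Apply Lemma 2.4 to $\mathbb E\chi_\gamma$ to obtain $v_n\colon\Pi_n\to[0,1]$. It has the same values on the two bands.

Call a cell centre $z$ *inner* if $B(z,L\varepsilon_n)\subset\Pi_n$. For such $z$, (3) gives
$$\operatorname{osc}(v_n,Q_z)\le\mathbb P\big(\gamma\text{ meets }B(z,(L+1)\varepsilon_n)\big)\le\sum_{d(z,z')<(L+2)\varepsilon_n}\pi(z').$$
By doubling,
$$\sum_{z\text{ inner}}\operatorname{osc}(v_n,Q_z)^2\le C/M_n.\tag{4}$$
Let $\mu_n$ be the measure with an atom of mass $M_n\operatorname{osc}(v_n,Q_z)^2$ at each inner $z$. Its total mass is at most $C$.

### Step 2: the limit

Let $s\in[2\varepsilon_n,r_n]$ be dyadic, and suppose $B(y,(L+3)s)\subset\Pi_n$. We claim that
$$\operatorname{osc}(v_n,B(y,s/L))^2\le\mu_n\{s/2<d(y,\cdot)<3s\}.\tag{5}$$

Let $t$ lie between two values of $v_n$ on $B(y,s/L)$. By (3), the level $\{v_n=t\}$ meets $B(y,s)$. By Lemma 2.4, it therefore contains a member of $\Gamma(y,s)$.

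Let $\rho$ be optimal for $\Gamma(y,s)$ with the present cells. It is supported on inner centres in the annulus of (5). Also $\sum\rho^2\le M_n$, because $M_m\le M_n$ for $m\le n$. Let $I_z$ be the convex hull of $v_n(Q_z)$. Then
$$\sum_z\rho(z)\mathbf 1_{I_z}(t)\ge1.$$
Integrating in $t$ and applying Cauchy–Schwarz proves (5).

Put $u_n=v_n\circ f_n^{-1}$, and let $K\subset U$ be compact. By (1), there is $\sigma>0$ with $B(y,\sigma r_n)\subset\Pi_n$ for all $y\in f_n^{-1}(K)$.

The dyadic annuli in (5) have bounded overlap. Summing over $m$ consecutive scales gives
$$\operatorname{osc}(v_n,B(y,c_K2^{-m}r_n))^2\le C/m$$
for all these $y$ and all large $n$. By (2), the $u_n$ are equicontinuous on $K$. So we may assume that $u_n\to u$ locally uniformly on $U$, and that $(f_n)_*\mu_n$ converges weakly to a finite measure $\mu$. The band values show that $u$ is nonconstant.

With $A=2\eta(6L)$, we have
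$$\operatorname{osc}(u,B(p,t))^2\le\mu(B(p,At))\qquad(p\in K,\ 0<t<t_K).\tag{6}$$
To see this, let $y=f_n^{-1}(p)$, and let $s_0$ be the largest distance from $y$ to a point of $f_n^{-1}(\bar B(p,t))$. Choose a dyadic $s\in(Ls_0,2Ls_0]$. By (1), estimate (5) applies when $t$ is small and then $n$ is large. Moreover,
$$f_n^{-1}(B(p,t))\subset B(y,s/L),\qquad f_n(B(y,3s))\subset\bar B(p,At/2).$$
Letting $n\to\infty$ gives (6).

### Step 3: the family is parallel

Let $h_1,\dots,h_l\colon V\to U$ be QS embeddings, and put $F=(u\circ h_1,\dots,u\circ h_l)$. Let $D$ be open with $\bar D\subset V$, and let $p\in D$. We must show that $F(p)\in F(\partial D)$.

Follow a path from $p$ to $\partial D$ for as long as $F$ stays constant. Either we reach $\partial D$, or we reach a point near which $F$ is not constant. So we may assume that $u\circ h_1$ is not constant near $p$. Transporting everything by $h_1$, we may also assume that $V\subset U$ and that $h_1$ is the inclusion.

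Let $J_n$ be the set of centres whose cells meet $f_n^{-1}(\bar D)$. For large $n$ these centres are inner, and the sets $f_n(Q_z)$ lie in a fixed compact subset of $V$.

Fix $i$, and put $\phi_n=h_i\circ f_n$ and $t_z=2\operatorname{diam}\phi_n(Q_z)$. The maps $\phi_n$ are uniformly QS, and $t_z\to0$ uniformly. For large $n$, the ball $B(\phi_nz,At_z)$ thus lies in the open set $h_i(V)$. By quasisymmetry it lies in $\phi_n(B(z,A'\varepsilon_n))$, with $A'$ independent of $n$ and $z$. These balls therefore have bounded overlap, and (6) gives
$$\sum_{z\in J_n}o_z^2\le C,\qquad\text{where }o_z=\sum_i\operatorname{osc}(u\circ h_i,f_n(Q_z)).$$
Set $\ell_n=\sum_{z\in J_n}o_z\mathbf 1_{I_z}$. By (4) and Cauchy–Schwarz,
$$\int\ell_n\,dt\le CM_n^{-1/2}\to0.$$

Let $W\subset D$ be a connected neighbourhood of $p$. The intervals $u_n(W)$ have length bounded below for large $n$. So there are $t_n\in u_n(W)$ with $\ell_n(t_n)\to0$. By Lemma 2.4, the set $\bar D\cap\{u_n=t_n\}$ contains a continuum joining $W$ to $\partial D$. Each coordinate of $F$ maps this continuum onto an interval of length at most $\ell_n(t_n)$.

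Hence $\operatorname{dist}(F(W),F(\partial D))=0$. Shrinking $W$ to $p$ gives $F(p)\in F(\partial D)$. This proves Theorem D. ∎

## 4. A function on the punctured sphere

Sections 4 and 5 prove the following statement, which we will also apply to carpets. Let $\mathcal G$ be the group of all QM homeomorphisms of $Z$. Let $\Lambda$ be the set of non-planar points; it is closed and $\mathcal G$-invariant.

**Theorem 4.1.** *Let $Z$ be a quasi-self-similar sphere that is not a quasisphere. Suppose that magnifiers exist at $(x,r)$ for all $x\in\Lambda$ and $r\le r_0$. Then alternative (b) of Theorem A holds, and $\Lambda=Z$.*

This implies Theorem A, since the QM homeomorphisms of a quasisphere have no common fixed point. We assume the hypotheses of Theorem 4.1 until the end of §5.

**Proposition 4.2.** *There are $a_0\in\Lambda$ and a nonconstant continuous $w\colon Z\setminus\{a_0\}\to\mathbb R$ such that $w$ is locally constant off $\Lambda$ and the family $\{w\circ g:g\in\mathcal G\}$ is parallel.*

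*Proof.* Let $u$ be the function from §3. From now on, $r_k=2^{-k}$.

**Choosing the balls.** Take a connected open set $U'$, with closure in $U$, on which $u$ is nonconstant. Put $b(z)=\operatorname{dist}(z,Z\setminus U')$. For large $k$ and $z\in N_k\cap U'$, define
$$e_k(z)=\operatorname{osc}(u,B(z,2r_k))^2,\qquad E_k=\sum_z b(z)^{4\nu}e_k(z).$$
By (6), $\sum_ze_k(z)\le C$. Cauchy–Schwarz along a fixed path in $U'$ on which $u$ is nonconstant gives $E_k\ge c2^{-\nu k}$.

Call $z$ *deep* if $b(z)\ge2^{-k/2}$. The other points contribute at most $C2^{-2\nu k}$ to $E_k$. So for large $k$, the deep points contribute at least $E_k/2$.

Since $(E_k)$ is bounded, infinitely many $k$ satisfy $E_{k+m}\le2E_k$ for all $m\ge0$. Restrict to these $k$. For deep $z$ and integers $1\le R\le2^{k/2-1}$, put
$$S(z,R,m)=\sum_{z'\in N_{k+m}\cap B(z,Rr_k)}e_{k+m}(z').$$
In this sum $b(z')\ge b(z)/2$. Each $z'$ occurs for at most $CR^\nu$ points $z$. Therefore
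$$\sum_{z\text{ deep}}b(z)^{4\nu}\sum_{R,m}R^{-\nu-2}2^{-m/2}S(z,R,m)\le C\sum_m2^{-m/2}E_{k+m}\le C'E_k.$$
Consequently some deep point $z_k$ satisfies $e_k(z_k)>0$ and
$$S(z_k,R,m)\le CR^{\nu+2}2^{m/2}e_k(z_k)\qquad(m\ge0,\ R\le2^{k/2-1}).\tag{7}$$

**Magnifying.** By (3) and Lemma 3.1, the ball $B(z_k,2Lr_k)$ contains a point $x_k\in\Lambda$. Let $g_k$ be a magnifier at $(x_k,r_k)$, and define
$$w_k=e_k(z_k)^{-1/2}\big(u\circ g_k^{-1}-u(z_k)\big),\qquad B_k(R)=g_k(B(z_k,Rr_k)).$$
By Theorem D, the functions $w_k\circ g$, for all $k$ and all $g\in\mathcal G$, form a parallel family.

Fix $o\notin U$, and pass to a subsequence with $g_k(o)\to a_0$. Since $d(o,z_k)/r_k\to\infty$, the following hold.

1. Each compact $K\subset Z\setminus\{a_0\}$ lies in $B_k(R)$ for some $R$ and all large $k$, by Lemma 2.1(b).
2. For fixed $R$ and large $k$, the sets $B_k(R)$ stay a definite distance from $a_0$, by estimate (2).
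3. For fixed $R$ and large $k$, the function $w_k$ is defined on $B_k(R)$ and satisfies $|w_k|\le C_R$ there. This follows from (3) and the case $m=0$ of (7).

**Convergence on a separating set.** Fix $K$ and $R$ as in item 1. For $t\in[R,2R]$, let
$$\Phi_k(t)=\sum_{m\ge0}2^{m/4}\sum_{\substack{z'\in N_{k+m}\\ |d(z',z_k)/r_k-t|<2^{-m}}}e_{k+m}(z').$$
By (7),
$$\int_R^{2R}\Phi_k\,dt\le\sum_m2^{m/4}\,2^{1-m}S(z_k,2R+1,m)\le C_Re_k(z_k).$$
Choose $t_k\in[R,2R]$ with $\Phi_k(t_k)\le C_Re_k(z_k)$, and let $\Sigma_k=\{y:d(y,z_k)=t_kr_k\}$. For all $y\in\Sigma_k$ and $m\ge0$,
$$\operatorname{osc}(u,B(y,2^{-m}r_k))^2\le C_R2^{-m/4}e_k(z_k).$$

Pass to a subsequence along which $g_k(\Sigma_k)$ has a Hausdorff limit $\Sigma$. By item 2, $a_0\notin\Sigma$. By estimate (2), for each $m$ there is $\kappa_m>0$ such that
$$\operatorname{osc}(w_k,B(p,\kappa_m))^2\le C_R2^{-m/4}$$
for all $p\in\Sigma$ and all large $k$. By Arzelà–Ascoli, a subsequence of $(w_k)$ converges uniformly on $\Sigma$.

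**Convergence inside.** Let $D$ be the union of the components of $Z\setminus\Sigma$ that do not contain $a_0$. Then $\partial D\subset\Sigma$, and $D\cup\Sigma$ is a compact subset of $Z\setminus\{a_0\}$.

Every path from $K$ to $a_0$ meets $g_k(\Sigma_k)$ for large $k$, and hence meets $\Sigma$. So $K\subset D\cup\Sigma$. Since $w_k$ and $w_l$ are parallel, for large $k,l$ we have
$$\sup_K|w_k-w_l|\le\sup_\Sigma|w_k-w_l|.$$
A diagonal subsequence therefore converges locally uniformly on $Z\setminus\{a_0\}$ to a continuous function $w$.

The limit is nonconstant, by item 2 and $\operatorname{osc}(w_k,B_k(2))=1$. Parallelism passes to locally uniform limits, because boundaries of open sets are compact. Local constancy off $\Lambda$ also passes to the limit.

Finally, if $a_0$ were planar, then $w$ would be constant on a punctured disc about $a_0$. Parallelism would then make $w$ constant everywhere. So $a_0\in\Lambda$. ∎

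## 5. The puncture is unique

Call the points of the orbit $\mathcal Ga_0$ *poles*. For a pole $a$, let
$$\mathcal F_a=\{w\circ g:\ g\in\mathcal G,\ g(a)=a_0\}.$$
For $x,y\ne a$, write $x\sim_ay$ if $f(x)=f(y)$ for all $f\in\mathcal F_a$. We call the equivalence classes *$a$-classes*. They have these properties:

- They are closed in $Z\setminus\{a\}$, and there are infinitely many of them.
- Each $g\in\mathcal G$ maps $a$-classes onto $g(a)$-classes.
- Each planar point is an interior point of its class.

**Lemma 5.1.** *Let $a\ne b$ be poles and $z\notin\{a,b\}$. Then $z\sim_ab$ or $z\sim_ba$. In particular, no three points are pairwise inequivalent for both $\sim_a$ and $\sim_b$.*

*Proof.* Otherwise there are $f\in\mathcal F_a$ and $f'\in\mathcal F_b$ with $f(z)\ne f(b)$ and $f'(z)\ne f'(a)$. Let $D$ be the complement of two sufficiently small closed balls about $a$ and $b$. By continuity, $(f,f')$ omits the value $(f(z),f'(z))$ on $\partial D$. This contradicts parallelism.

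For the last assertion, two of any three points satisfy the same alternative. ∎

**Lemma 5.2.** *Suppose that there is more than one pole, or that some class has nonempty interior. Let $a$ be a pole. Then there is $c\in(0,1)$ such that*
$$\text{every ball of radius }r\le r_0\text{ contains a ball of radius }cr\text{ lying in one }a\text{-class.}\tag{8}$$

*Proof.* We first find $\sigma>0$ such that, for every pole $b$, there are two $\sigma$-balls at distance at least $\sigma$ from each other, each lying in a $b$-class.

If the pole is unique, this follows at once from the hypothesis. Otherwise, fix distinct poles $a_1,a_2$ and functions $f_i\in\mathcal F_{a_i}$. For each $i$, choose three small closed balls in $Z\setminus\{a_i\}$ with pairwise disjoint $f_i$-images. Given $b$, choose $i$ with $a_i\ne b$. On two of the three balls, $f_i$ omits the value $f_i(b)$. By Lemma 5.1, these two balls lie in the $b$-class of $a_i$. This gives $\sigma$.

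Now consider a ball $B(y,r)$. If $B(y,r/4)$ misses $\Lambda$, then $B(y,r/(4L))$ lies in one class, by (3).

Otherwise take $x\in\Lambda\cap B(y,r/4)$ and a magnifier $g$ at $(x,r/(4R))$. Here $R$ is a constant chosen by Lemma 2.1(b) so that $g(Z\setminus B(x,r/4))$ has diameter less than $\sigma$. This set misses one of the two balls for the pole $g(a)$, say $B(p,\sigma)$. Then $g^{-1}p\in B(x,r/4)$. By (1), $g$ maps $B(g^{-1}p,cr)$ into $B(p,\sigma)$ for a uniform $c\le\frac14$. ∎

**Proposition 5.3.** *Property (8) is impossible.*

*Proof.* Assume (8). The classes with nonempty interior then have dense union. There are infinitely many of them, since a finite union of classes is a proper closed subset of $Z\setminus\{a\}$. We will show that each of them occupies a definite part of every sufficiently small ball about $a$, which contradicts doubling.

Fix a class $P$ with nonempty interior.

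**Step 1: a boundary point at which $P$ is visible at all scales.** Call $z$ a *$j$-centre* of a class if that class contains $B(z,cr_j)$. Let $O_j$ be the open $r_j$-neighbourhood of the set of $j$-centres of $P$. Let $O_j'$ be the open $r_j$-neighbourhood of the set of $j$-centres of all other classes. By (8), $O_j\cup O_j'=Z$ for large $j$.

Take a path in $Z\setminus\{a\}$ from an interior point of $P$ to an interior point of another class. For large $j$ it meets both $O_j$ and $O_j'$, so it contains a point $x_j\in O_j\cap O_j'$. Start with one such $j$.

Given $x_j$, the ball $B(x_j,r_j)$ contains a $j$-centre $y_j$ of $P$ and a $j$-centre $y_j'$ of some class $P_j'\ne P$. Both are also $(j+1)$-centres. A path joining them in $B(x_j,Lr_j)$ therefore contains a point $x_{j+1}\in O_{j+1}\cap O_{j+1}'$. Continue inductively.

The points $x_j$ converge to a point $x$, with $d(x,x_j)\le2Lr_j$. If the starting index is large, then $x\ne a$. Since $y_j\to x$, we have $x\in P$. Since $y_j'\to x$, the point $x$ is not interior to $P$. Hence $x\in\Lambda$, and
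$$cr_j\le d(x,y_j)\le3Lr_j,\qquad d(x,y_j')\le3Lr_j.\tag{9}$$
The sequence $P_j'$ is not eventually constant, because classes are closed and $x\in P$.

**Step 2: magnifications that preserve $a$ and $P$.** For infinitely many $k$, the three balls
$$B(y_k,cr_k),\qquad B(y_k',cr_k),\qquad B(y_{k+1}',cr_{k+1})$$
lie in three different classes. Let $g_k$ be a magnifier at $(x,r_k)$. By (2), the three images under $g_k$ contain balls of a fixed radius. Along a subsequence they therefore contain three fixed points $p_1,p_2,p_3$, respectively.

These points are pairwise inequivalent for each of the poles $g_k(a)$. By Lemma 5.1, $g_k(a)$ is independent of $k$. So is $g_k(P)$, which is the class of $p_1$.

Fix an index $k_0$ in the subsequence, and put $h_k=g_{k_0}^{-1}g_k$. Then
$$h_k(a)=a,\qquad h_k(P)=P.$$
The maps $h_k$ are $\tilde\eta$-QM, where $\tilde\eta$ depends only on $\eta$; we may assume $\tilde\eta(1)\ge1$. By (2), the points $h_k(x)$ and $h_k(y_k)$ stay in a compact set $K\subset Z\setminus\{a\}$. By Lemma 2.1(b), $h_k(y_j)\to a$ as $k\to\infty$, for each fixed $j$.

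**Step 3: transport to the pole.** Put
$$d_a(y,z)=\frac{d(y,z)}{d(y,a)\,d(z,a)}.$$
The quotient $d_a(y,z)/d_a(y,z')$ is a cross-ratio of $y,a,z,z'$. Hence
$$\frac{d_a(h_ky,h_kz)}{d_a(h_ky,h_kz')}\le\tilde\eta\Big(\frac{d_a(y,z)}{d_a(y,z')}\Big).\tag{10}$$
Let $C_1=\tilde\eta(18L/c)$. This constant does not depend on $P$.

Fix a large $j_1$ with $3Lr_{j_1}\le d(x,a)/2$. For $j\ge j_1$, (9) gives
$$d_a(x,y_j)\le(18L/c)\,d_a(x,y_{j+1}).$$
So the numbers $\Delta_{k,j}=d_a(h_kx,h_ky_j)$ satisfy $\Delta_{k,j}\le C_1\Delta_{k,j+1}$. By Step 2, $\Delta_{k,k}$ is bounded while $\Delta_{k,j_1}\to\infty$. Thus for every large $T$ there are $k$ and $j\ge j_1$ with
$$T\le\Delta_{k,j}\le C_1T.\tag{11}$$
Put $y=h_k(y_j)\in P$.

If $q\notin P\cup\{a\}$, then $d(y_j,q)\ge cr_j$, and so
$$\frac{d(y_j,q)}{d(q,a)}\ge\frac{cr_j}{cr_j+d(y_j,a)}\ge\frac c{6L}\cdot\frac{d(y_j,x)}{d(x,a)}.$$
That is, $d_a(y_j,x)\le(6L/c)\,d_a(y_j,q)$. By (10), (11) and $h_k(P)=P$,
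$$d_a(y,q)\ge T/C_1\qquad\text{for all }q\notin P\cup\{a\}.\tag{12}$$

Since $h_kx\in K$, (11) forces $y\to a$ as $T\to\infty$. Then $d(h_kx,y)/d(h_kx,a)\to1$. So for all large $T$, (11) gives
$$\frac1{2C_1T}\le d(y,a)\le\frac2T.\tag{13}$$

**Step 4: counting.** Take any $N$ classes with nonempty interior, and one $T$ that is large enough for all of them. By (12) and (13), we obtain $N$ points of $\bar B(a,2/T)$ whose mutual distances are at least $1/(4C_1^3T)$. Doubling bounds $N$ in terms of $C_1$. But $N$ was arbitrary, a contradiction. ∎

*Proof of Theorem 4.1.* By Lemma 5.2 and Proposition 5.3, there is exactly one pole $a$, and every $a$-class is nowhere dense. So $\mathcal G$ fixes $a$ and permutes the classes. Planar points are interior to their classes, so $\Lambda=Z$.

Let $D$ be open with $a\notin\bar D$. By parallelism and compactness of $\partial D$, every class that meets $D$ also meets $\partial D$. A compact component of a class would have a neighbourhood $D$ of this kind whose boundary misses the class. Hence no class has a compact component. ∎

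## 6. Carpets

Let $(X,d)$ be a carpet with QM symmetries. We fill its holes with discs and apply Theorem 4.1. The filling strategy goes back to Bonk, Kleiner and Heinonen, and is developed in [Ha]; we give the version we need. All implied constants below are uniform.

### Step 1: the peripheral circles

By Lemma 2.1 and (1), $X$ is doubling. Its peripheral circles $C_i$ are disjoint, are permuted by homeomorphisms, and have diameters tending to zero.

Let $y,z\in C_i$, and let $m$ be the smaller diameter of the two arcs between them. Apply a magnifier at $(y,\min(r_0,m/4))$. By (1), both image arcs have diameter bounded below. So the image circle belongs to a fixed finite family, and the images of $y,z$ are a definite distance apart. By (1) again, $d(y,z)\gtrsim m$.

The same argument, applied to points of two different circles, gives
$$\operatorname{dist}(C_i,C_l)\gtrsim\min(\operatorname{diam}C_i,\operatorname{diam}C_l).$$
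Thus the circles are uniformly relatively separated and have uniformly bounded turning. A doubling Jordan curve of bounded turning is a quasicircle, quantitatively [TV]. So there are uniformly QS homeomorphisms $\varphi_i\colon\mathbb S^1\to C_i$.

### Step 2: filling

Attach a closed unit disc $\bar\Omega_i$ to $X$ along each $\varphi_i$, and call the resulting set $Z$. For $z\in\bar\Omega_i$, let $z^*$ be a nearest point of $\mathbb S^1$, and put $\tau_z=1-|z|$. Define
$$\psi_z(t)=\operatorname{diam}\varphi_i(\mathbb S^1\cap\bar B(z^*,t)),\qquad\Psi_z(s)=\frac{s\,\psi_z(s+\tau_z)}{s+\tau_z}.$$
For distinct $z,z'\in\bar\Omega_i$, put
$$q(z,z')=\Psi_z(|z-z'|)+\Psi_{z'}(|z-z'|).$$
The two summands are comparable, because $\varphi_i$ is QS.

QS maps of connected spaces have power distortion [He, Chapter 11]. So for some $\alpha\in(0,1]$,
$$(t/t')^{1/\alpha}\lesssim\psi_z(t)/\psi_z(t')\lesssim(t/t')^\alpha\qquad(0<t\le t'\le3).$$
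The same bounds hold for $\Psi_z$ on $(0,2]$, since it is comparable to a linear function below $\tau_z$ and to $\psi_z$ above $\tau_z$. Thus $q$ is a quasi-metric on $\bar\Omega_i$ that is uniformly QS equivalent to the Euclidean metric. On $C_i$ it is comparable to $d$.

Identify $z^*$ with its image in $C_i$, and put $z^*=z$ for $z\in X$. For distinct points that do not lie in a common open disc, define
$$q(z,z')=q(z,z^*)+d(z^*,z'^*)+q(z'^*,z').$$
For $z\in\Omega_i$ and $y\in C_i$ we have $q(z,z^*)\lesssim q(z,y)$. It follows that the two definitions are comparable where both apply, and that $q$ is a quasi-metric on $Z$.

By [He, Proposition 14.5], some power $q^\theta$ is comparable to a metric, which we now call $d$. It is QS equivalent to the old metric on $X$, and uniformly QS equivalent to the Euclidean metric on each disc. For some constant $K_0$,
$$\operatorname{dist}(z,C_i)\le K_0\operatorname{dist}(z,Z\setminus\Omega_i)\quad(z\in\Omega_i),\qquad\operatorname{diam}\Omega_i\le K_0\operatorname{diam}C_i.\tag{14}$$

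Identify $X$ topologically with the standard carpet in $\mathbb S^2$, and extend this identification over each disc. The disc diameters tend to zero on both sides, so the extension is a homeomorphism. Hence $Z$ is a sphere.

### Step 3: extending the symmetries

**Lemma 6.1.** *Every $\eta$-QM homeomorphism $g$ of $X$ extends to an $\eta'$-QM homeomorphism of $Z$, with $\eta'$ independent of $g$.*

*Proof.* In disc coordinates, $g$ induces uniformly QM maps of $\mathbb S^1$. Normalizing by Möbius maps and applying the Beurling–Ahlfors extension, we extend $g$ to a homeomorphism of $Z$ that is uniformly QM on each closed disc.

Choose $p\in X$ on no peripheral circle. Use $d_p$ on $Z\setminus\{p\}$ and $d_{g(p)}$ on $Z\setminus\{g(p)\}$, defined as in §5. These have the same cross-ratios as $d$, and each is within a factor 4 of a metric [BHX]. It suffices to show that $g$ is uniformly QS for them.

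First, (14) persists, with a larger $K_0$. Let $z\in\Omega_i$ and $H=\operatorname{dist}(z,Z\setminus\Omega_i)\le d(z,p)$. By (14) and connectedness, there are $z_1,z_2\in C_i$ within distance $CH$ of $z$ whose distances from each other and from $p$ are $\gtrsim H$. Then
$$d_p(z,z_1)\lesssim\frac H{d(z,p)^2}\approx d_p(z_1,z_2),\qquad d_p(z,y)\gtrsim\frac H{d(z,p)^2}\quad(y\notin\Omega_i).$$
These estimates give (14) for $d_p$, and the same argument applies to $d_{g(p)}$.

As in (10), $g$ is uniformly QS on $X\setminus\{p\}$. It is uniformly QS on each $\bar\Omega_i$ by the three-point criterion, applied to a triple in $C_i$.

Write $|yz|=d_p(y,z)$ and $|yz|'=d_{g(p)}(gy,gz)$. For $z\in\Omega_i$, let $z^\circ$ be a $d_p$-nearest point of $C_i$. For $z\in X$, let $z^\circ=z$. By (14) and quasisymmetry on $\bar\Omega_i$,
$$|zz^\circ|\lesssim|zy|,\qquad|zz^\circ|'\lesssim|zy|'\qquad(z\in\Omega_i,\ y\notin\Omega_i).\tag{15}$$

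*Claim.* If $y\ne z$ and $|zy|\ge|zz^\circ|/K_0$, then there is $x\in X\setminus\{p\}$ with $|z^\circ x|\approx|zy|$ and $|z^\circ x|'\approx|zy|'$.

Suppose first that $y,z\in\bar\Omega_i$. By (14), there is $x\in C_i$ with $|z^\circ x|\approx|zy|$. Quasisymmetry on $\bar\Omega_i$ gives the second comparison.

Otherwise, (15) gives
$$|zy|\approx|zz^\circ|+|z^\circ y^\circ|+|y^\circ y|,$$
and the same holds with primes. By the first case, each nonzero outer summand can be replaced, in both formulas, by the length of a pair in $X$ containing $z^\circ$ or $y^\circ$. We obtain at most three pairs in $X$. All lie within distance $C|zy|$ of $z^\circ$, and the longest has length comparable to $|zy|$. Choose $x$ in the connected unbounded set $X\setminus\{p\}$ with $|z^\circ x|=|zy|$. Quasisymmetry on $X\setminus\{p\}$ shows that the sum of the image lengths is comparable to $|z^\circ x|'$. This proves the claim.

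It remains to bound $|zy_1|'/|zy_2|'$ in terms of $|zy_1|/|zy_2|$. Call $y$ *near* if $|zy|<|zz^\circ|/K_0$. A near point lies in the same disc as $z$.

- If both $y_1$ and $y_2$ are near, use quasisymmetry on that disc.
- If neither is near, use the claim and quasisymmetry on $X\setminus\{p\}$.
- If exactly one is near, factor the ratio through $|zz^\circ|$. One factor is controlled by quasisymmetry on the closed disc, and the other by the previous case. The two factors are either both bounded above or both bounded below, so the bounds combine into one distortion function. ∎

### Step 4: proof of Theorem B

By Lemma 6.1, $Z$ has magnifiers at every point of $X$ and every small scale.

It follows that $Z$ is quasi-self-similar. If a ball $B(y,r)$ lies in some $\Omega_i$, rescale it in disc coordinates and place it in $\Omega_1$. Otherwise $\operatorname{dist}(y,X)\le K_0r$, and we restrict a magnifier.

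Points of the open discs are planar, so $\Lambda\subset X\ne Z$. By Theorem 4.1, $Z$ is a quasisphere.

Thus $X$ is quasisymmetric to a carpet in $\mathbb S^2$ whose peripheral circles are uniformly relatively separated uniform quasicircles. By Bonk's theorem [Bo, Corollary 1.2], every such carpet is quasisymmetric to a round carpet $X'$. The carpet $X'$ again has QM symmetries.

Next, $X'$ has area zero. Fix two of its peripheral circles and a large constant $R$. If $g$ is a magnifier at $(x,r/R)$, then $g(X'\setminus B(x,r))$ misses one of the two circles. By (1), the preimage of that circle is a peripheral circle in $B(x,r)$ of diameter $\gtrsim r$. So $X'$ has no Lebesgue density points.

Every QS homeomorphism of a round carpet of area zero is the restriction of a Möbius transformation [BKM]. Let $\Gamma\le\operatorname{Isom}(\mathbb H^3)$ be the stabilizer of $X'$, a closed subgroup. Its identity component preserves each complementary disc. It therefore fixes $X'$ pointwise and is trivial. So $\Gamma$ is discrete.

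The group $\Gamma$ contains all the QM symmetries of $X'$, so it acts cocompactly on distinct triples of $X'$. Since $X'$ is connected, every point of its convex hull is uniformly close to the centre of such a triple. Hence $\Gamma$ acts cocompactly on the hull. It is therefore convex cocompact, with limit set $X'$. ∎

## 7. Hyperbolic spaces and groups

*Proof of Corollary C.* Quasi-isometries with uniform constants induce uniformly QM maps of $\partial Y$ [P]. Moving the centre of an ideal triangle close to the base point makes its vertices uniformly separated. So $\partial Y$ has QM symmetries.

Every point of $Y$ is uniformly close to a bi-infinite geodesic, so $Y$ is visual. A QS homeomorphism between connected boundaries of visual hyperbolic spaces is induced by a quasi-isometry [BS]. Now apply Theorems A and B. The converse in part 1 holds because $\operatorname{Isom}(\mathbb H^3)$ fixes no boundary point. ∎

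Finally, let $G$ be a hyperbolic group with sphere boundary. Its boundary action is uniformly QM, cocompact on triples, and without a common fixed point. By Theorem A, $\partial G$ is a quasisphere. The Sullivan–Tukia argument in [BK2, §5] then gives a geometric action on $\mathbb H^3$. So Theorem A contains both [BK2, Theorem 1.1] and the main theorem of [O].
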